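# Viscosity limits for zeroth order operators without analyticity: the sharp scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galkowski and Zworski proved that, for an analytic zeroth order operator $P$ on a torus with an escape function, the eigenvalues of $P+i\nu\Delta$ near the real axis converge as $\nu\to0$. We determine what holds without analyticity. The viscosity limit holds down to depth $\nu^{1/3}|\log\nu|^{2/3}$ for smooth symbols on any closed manifold, and down to depth $\nu^{(s-1)/(3s-1)}$ for Gevrey-$s$ symbols on tori. In these regions we locate every eigenvalue up to $O(\nu^2)$ and bound the resolvent. Both depths are optimal. The Galkowski–Zworski theorem fails after a generic smoothing perturbation of any Gevrey order $s>1$.

## 1. Introduction

### Setting

Let $M$ be a closed Riemannian manifold. Put $\Lambda=(1-\Delta)^{1/2}$ and $\|u\|_r=\|\Lambda^ru\|_{L^2}$. We write $\Psi^\mu=\Psi^\mu_\infty$ for the pseudodifferential operators with symbols in $S^\mu=S^\mu_{1,0}$.

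**Whenever $1\le s<\infty$, we take $M=\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$.** In that case $S^\mu_s$ consists of the symbols with
$$|\partial_x^\alpha\partial_\xi^\beta b|\le C^{1+|\alpha|+|\beta|}(\alpha!\beta!)^s\langle\xi\rangle^{\mu-|\beta|}.$$
For $b=\sum_le^{il\cdot x}\hat b_l(\xi)$ put $\operatorname{Op}_t(b)=\sum_le^{il\cdot x}\hat b_l(D+tl)$. Let $\Psi^\mu_s$ be the span of these operators for $b\in S^\mu_s$ and $0\le t\le1$. By Cauchy's estimates, $S^0_1$ is the symbol class of [GZ].

Let $P\in\Psi^0$ be self-adjoint, with real principal symbol $p$, and let $I$ be a compact interval. We use the escape condition of [GZ], in the uniform form in which it is applied in [GZ, §7.2]:

**(H)** There are a real $G\in S^1$ and $\delta>0$ such that $H_pG\ge\delta$ wherever $\operatorname{dist}(p,I)\le\delta$ and $|\xi|\ge1/\delta$.

An example is $P=\langle D\rangle^{-1}D_{x_2}-2\cos x_1$ on $\mathbb T^2$, with $G=-\xi_1\sin x_1$ and $I$ a small interval around $0$.

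The viscosity is a self-adjoint $Q\in\Psi^m$, $m>0$, with $\langle Qu,u\rangle\ge q\|u\|_{m/2}^2-C\|u\|^2$ for some $q>0$. The main case is $Q=-\Delta$, $m=2$. Put
$$P_\nu=P-i\nu Q,\qquad h=\nu^{1/(m+1)}.$$
The operator $P_\nu$ has domain $H^m$ and compact resolvent.

### Previous results

The inviscid theory is due to Colin de Verdière–Saint-Raymond [CS], Colin de Verdière [C] and Dyatlov–Zworski [DZ]. With viscosity, the following is known.

- Galkowski and Zworski [GZ, Theorem 1] treat analytic $P$ on $\mathbb T^n$. In some fixed complex neighbourhood of an energy satisfying (H), $\operatorname{spec}(P+i\nu\Delta)$ converges to a discrete set of resonances.
- In the same setting, Wang [W] computes the first derivative in $\nu$ of the eigenvalue converging to a simple eigenvalue of $P$.
- Jézéquel and Wang [JW] prove a $\nu$-independent eigenvalue-free region for viscous internal waves in planar domains, again assuming analyticity.
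- For smooth symbols, Frantz and Wrochna [FW] describe the forced evolution up to times $\nu^{-1/3-}$.

Related eigenvalue-free regions are known for smooth and Gevrey semiclassical operators [DSZ, S, X]. These results do not cover general $P$, because the rescaled symbol $p(x,\xi/\sqrt\nu)-i|\xi|^2$ is singular at $\xi=0$, exactly where its values approach the real axis.

To my knowledge, neither a non-analytic version of [GZ, Theorem 1] nor the necessity of analyticity was known.

### New results

Define
$$\gamma_s(\nu)=\nu^{\frac{s-1}{(m+1)s-1}}\quad(1\le s<\infty),\qquad \gamma_\infty(\nu)=\nu^{\frac1{m+1}}\big(\log\tfrac1\nu\big)^{\frac m{m+1}}.$$
Note that $h=o(\gamma_s)$. Under (H), the set $E$ of eigenvalues of $P$ in $I$ is finite, and the eigenprojections $\Pi_\lambda$ have finite rank and smooth range (Lemma 4). Let $\mu_{\lambda,j}$ be the eigenvalues of $\Pi_\lambda Q\Pi_\lambda$ on $\operatorname{Ran}\Pi_\lambda$.

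**Theorem 1.** *Let $1\le s\le\infty$, $P\in\Psi^0_s$ and $Q\in\Psi^m_s$. Assume (H), and that the endpoints of $I$ are not eigenvalues of $P$. Let $\kappa>0$ be sufficiently small if $s<\infty$, and arbitrary if $s=\infty$. Put*
$$\Omega_\nu=\{\operatorname{Re}\omega\in I,\ \operatorname{Im}\omega\ge-\kappa\gamma_s(\nu)\}.$$
*Then the following hold for small $\nu>0$.*

*(a) The spectrum of $P_\nu$ in $\Omega_\nu$, with algebraic multiplicity, consists exactly of points*
$$\lambda-i\nu\mu_{\lambda,j}+O(\nu^2),\qquad\lambda\in E,\quad1\le j\le\operatorname{rank}\Pi_\lambda.$$

*(b) If $\omega\in\Omega_\nu$ and $\operatorname{dist}(\omega,E)\ge h$, then*
$$\|(P_\nu-\omega)^{-1}\|\le Ch^{-1}\exp\big(C\nu^{-1/m}\max(0,-\operatorname{Im}\omega)^{1+1/m}\big).$$

Since $\gamma_1=1$, the case $s=1$ implies [GZ, Theorem 1]. The neighbourhood obtained this way is small enough to contain no non-real resonances.

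For the converse, let $\mathcal K_s$, $1<s<\infty$, be the real Hilbert space of self-adjoint $K$ with $\|e^{\Lambda^{1/s}}Ke^{\Lambda^{1/s}}\|_{HS}<\infty$. Let $\mathcal K_\infty$ be the Fréchet space of self-adjoint smoothing operators, with norms $\|\Lambda^jK\Lambda^j\|_{HS}$. We check in §5 that $\mathcal K_s\subset\Psi^0_s$. Adding $K\in\mathcal K_s$ to $P$ does not affect (H).

**Theorem 2.** *Let $1<s\le\infty$ and $Q=\Lambda^m-1$, which is $-\Delta$ when $m=2$. Let $P$ be self-adjoint, with $P\in\Psi^0_1$ if $s<\infty$ and $P\in\Psi^0$ if $s=\infty$. Let $\gamma:(0,1]\to(0,\infty)$ be continuous and bounded, with $\gamma(\nu)/\gamma_s(\nu)\to\infty$ as $\nu\to0$.*

*Then, for all $K$ in a residual subset of $\mathcal K_s$ and every $\lambda\in\operatorname{spec}_{\rm ess}P$, there are $\nu_j\to0$ and $\omega_j\in\operatorname{spec}(P+K-i\nu_jQ)$ such that*
$$\operatorname{Re}\omega_j\to\lambda,\qquad\operatorname{Im}\omega_j/\gamma(\nu_j)\to-1.$$

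These eigenvalues are not among those in Theorem 1(a), since $\gamma(\nu)\gg\nu$. Hence **$\gamma_s$ cannot be replaced by any function of larger order.** Taking for $\gamma$ all positive rational constants gives the following.

**Corollary.** *For $P,Q,s$ as in Theorem 2 and generic $K\in\mathcal K_s$, every point of $\operatorname{spec}_{\rm ess}P-i[0,\infty)$ is a limit of eigenvalues of $P+K-i\nu_jQ$ along some sequence $\nu_j\to0$. In particular, [GZ, Theorem 1] is false in $C^\infty$ and in every Gevrey class $s>1$.*

### Method

As in [CS, C], the quantization $A$ of $G$ is a conjugate operator in the sense of Mourre [M]. Conjugate operators were applied to viscous shear flows in [GNRS]. Exponential weights built from escape functions go back to Helffer and Sjöstrand, and underlie [GZ, DSZ].

Our weight is bounded: for $m=2$ it is $\exp(\varepsilon R\sin(A/R))$ with $R\sim(\varepsilon/\nu)^{1/2}$. The commutator supplies damping below frequency $R$, and the viscosity supplies it above $R$. The regularity of $P$ limits the size of $\varepsilon R$, and this determines $\gamma_s$.

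Theorem 2 uses Combes–Thomas and Agmon type estimates, and the standard principle that a small perturbation turns a quasimode into an eigenfunction.

## 2. Commutators and weights

**Lemma 1.** *On $\mathbb T^n$, the function $G$ in (H) can be chosen in $S^1_1$.*

*Proof.* For small $t>0$ put
$$G_t(x,\xi)=\pi^{-n}\iint G(x+ty,\xi+t\langle\xi\rangle z)e^{-|y|^2-|z|^2}\,dy\,dz.$$
Differentiate under the integral. Use the mean value theorem where $t|z|\le1/2$, and the Gaussian decay elsewhere. This gives $\partial_x(G_t-G)=O(t\langle\xi\rangle)$ and $\partial_\xi(G_t-G)=O(t)$. Hence $H_pG_t=H_pG+O(t)$.

We also have
$$G_t(x,\xi)=(\pi t^2)^{-n}(1+\xi^2)^{-n/2}\iint G(x',\xi')\exp\Big(-\frac{(x-x')^2}{t^2}-\frac{(\xi-\xi')^2}{t^2(1+\xi^2)}\Big)dx'd\xi'.$$
If $|\operatorname{Im}\xi|\le c\langle\operatorname{Re}\xi\rangle$ with $c$ small, then
$$\operatorname{Re}\frac{(\xi-\xi')^2}{1+\xi^2}\ge\frac{|\operatorname{Re}\xi-\xi'|^2}{2\langle\operatorname{Re}\xi\rangle^2}-1.$$
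So $G_t$ is holomorphic and $O_t(\langle\operatorname{Re}\xi\rangle)$ for these $\xi$ and $|\operatorname{Im}x|\le1$. Cauchy's estimates give $G_t\in S^1_1$. ∎

**Lemma 2.** *Let $s<\infty$, $A=\operatorname{Op}_{1/2}(G)$ with $G\in S^1_s$, and $B\in\Psi^\mu_s$ with $\mu\ge0$. For every $r$ there is $C$ such that*
$$\|\operatorname{ad}_A^kB\|_{H^r\to H^{r-\mu}}\le C^{k+1}k!^s\qquad(k\ge0).\tag{1}$$

*Proof.* We may take $B=\operatorname{Op}_t(b)$ and $k\ge1$. For some $\varrho>0$,
$$|\partial^\beta\hat b_l(\xi)|\le C^{1+|\beta|}|\beta|!^se^{-\varrho|l|^{1/s}}\langle\xi\rangle^{\mu-|\beta|},$$
and the same holds for $\hat G_l$ with $\mu=1$. Put $a_l=\hat G_l(\cdot+l/2)$ and $\sigma_j=l_0+\dots+l_j$. Then
$$\operatorname{ad}_A^kB=\sum_{l_0,\dots,l_k}e^{i\sigma_k\cdot x}c_k(D),$$
where $c_0=\hat b_{l_0}(\cdot+tl_0)$ and
$$c_j=\big(a_{l_j}(\cdot+\sigma_{j-1})-a_{l_j}\big)c_{j-1}-a_{l_j}\big(c_{j-1}(\cdot+l_j)-c_{j-1}\big).\tag{2}$$
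Let $S=1+\sum_j|l_j|$ and $e_j=e^{-\varrho|l_j|^{1/s}}$. We claim that
$$|c_k(\xi)|\le C^{k+1}S^\mu(S+k^s)^k\langle\xi\rangle^\mu\prod_j\langle l_j\rangle e_j.\tag{3}$$

The number $c_k(\xi)$ is a sum of $2^k$ products of values of $\hat b_{l_0}$ and the $\hat G_{l_j}$, at points within distance $S$ of $\xi$. This proves (3) when $\langle\xi\rangle\le2S$.

Suppose $\langle\xi\rangle>2S$. Then $\langle\eta\rangle\asymp\langle\xi\rangle$ for $|\eta-\xi|\le S$. Let $\mathcal B_j$ be the closed ball about $\xi$ of radius $\sum_{i>j}|l_i|$. For a large constant $C_*$ put
$$|c|_j=\max_{|\beta|\le k-j}\Big(\frac{\langle\xi\rangle}{C_*k^s}\Big)^{|\beta|}\sup_{\mathcal B_j}|\partial^\beta c|.$$
Then $|c_0|_0\le Ce_0\langle\xi\rangle^\mu$. If $|\partial^\beta g|\le g_0C^{|\beta|}|\beta|!^s\langle\xi\rangle^{-|\beta|}$ on $\mathcal B_j$, then Leibniz's rule and $\binom ki i!^s\le k^{si}$ give
$$|gc|_j\le g_0\sum_i(C/C_*)^i|c|_j\le2g_0|c|_j.$$
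This applies to the two multipliers in (2), with $g_0=Ce_jS$ and $g_0=Ce_j\langle\xi\rangle$ respectively. The mean value theorem gives
$$|c_{j-1}(\cdot+l_j)-c_{j-1}|_j\le C|l_j|k^s\langle\xi\rangle^{-1}|c_{j-1}|_{j-1}.$$
Thus $|c_j|_j\le Ce_j(S+|l_j|k^s)|c_{j-1}|_{j-1}$, which proves (3).

Multiplication by $e^{i\sigma_k\cdot x}$ has norm $O(S^{|r-\mu|})$ on $H^{r-\mu}$. By subadditivity, $\prod_je_j^{1/2}\le e^{-\varrho(S-1)^{1/s}/2}$, and
$$\sup_{S\ge1}S^{\mu+|r-\mu|}(S+k^s)^ke^{-\varrho(S-1)^{1/s}/2}\le C^{k+1}k!^s.$$
Finally $\sum_{l_0,\dots,l_k}\prod_j\langle l_j\rangle e_j^{1/2}\le C^{k+1}$. This proves (1). ∎

Now let $M$ be arbitrary. A symmetric $A\in\Psi^1$ is essentially self-adjoint on $C^\infty$, and the standard energy estimate gives $\|e^{itA}\|_{H^r\to H^r}\le e^{C_r|t|}$.

Fix a real function $f(t)=\int e^{i\tau t}d\varpi(\tau)$, where $\varpi$ is a compactly supported finite complex measure. For $R\ge1$ and real $\varepsilon$ put
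$$F=Rf(A/R),\qquad B_\varepsilon=e^{-\varepsilon F}Be^{\varepsilon F}.$$
The operator $F$ is self-adjoint on $L^2$ and has norm $O(R)$ on each $H^r$.

**Lemma 3.** *Let $B\in\Psi^\mu$ and $r\in\mathbb R$. If $s<\infty$, assume (1). As operators $H^r\to H^{r-\mu}$,*
$$B_\varepsilon=B+\varepsilon[B,F]+O(\varepsilon^2),\qquad[B,F]=O(1).\tag{4}$$
*This holds uniformly for small $|\varepsilon|$ and $R\ge1$, subject to:*

- *no further condition, if $s=1$;*
- *$R|\varepsilon|^{s/(s-1)}\le c_1$ for a small constant $c_1$, if $1<s<\infty$;*
- *$|\varepsilon|R\le C'\log(1/|\varepsilon|)$ for any fixed $C'$, if $s=\infty$.*

*The constants are unchanged when a real number is added to $A$. If $\mu=0$, then on $L^2$*
$$i[B,F]=f'(A/R)\,i[B,A]+O(R^{-1}).\tag{5}$$

*Proof.* Duhamel's formula gives
$$[F,B]=\int\!\!\int_0^1i\tau\,e^{i\theta\tau A/R}[A,B]e^{i(1-\theta)\tau A/R}\,d\theta\,d\varpi(\tau).$$
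This implies (5), since $\|[e^{itA},[A,B]]\|\le|t|\|\operatorname{ad}_A^2B\|$.

Because $F$ commutes with $e^{itA}$, iteration gives $\|\operatorname{ad}_F^kB\|\le C_0^k\|\operatorname{ad}_A^kB\|$. Suppose $t_k\ge(C_0|\varepsilon|)^k\|\operatorname{ad}_A^kB\|/k!$. By Taylor's formula, for every $N\ge2$ the remainder in (4) is at most
$$\sum_{2\le k<N}t_k+e^{C|\varepsilon|R}t_N.$$

If $s=\infty$, take a fixed $N\ge CC'+2$.

Otherwise take $t_k=C_2(C_2|\varepsilon|)^kk!^{s-1}$. If $s=1$, let $N\to\infty$. If $s>1$, let $N=\lfloor(eC_2|\varepsilon|)^{-1/(s-1)}\rfloor$. Then $t_k\le e^{2-k}t_2$ for $2\le k\le N$, and $C|\varepsilon|R\le N$ when $c_1$ is small. ∎

## 3. The inviscid operator

In §§3–4, $A\in\Psi^1$ is symmetric with principal symbol $G$. If $s<\infty$, we take $G$ from Lemma 1 and $A=\operatorname{Op}_{1/2}(G)$.

**Lemma 4.** *Assume (H). The eigenfunctions of $P$ with eigenvalue in $I$ are smooth and span a finite-dimensional space. If $\Pi$ is the orthogonal projection onto that space, there are $a,C_M>0$ such that*
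$$i[P,A]+C_M\big((P-\lambda)^2+\Pi\big)\ge a\qquad(\lambda\in I).\tag{6}$$

*Proof.* Let $P\varphi=\lambda\varphi$ with $\varphi\in L^2$ and $\lambda\in I$. For every $W\in\Psi^1$ we have the virial identity $\langle[P,W]\varphi,\varphi\rangle=0$. Indeed, it holds for $WJ$ with $J$ a Friedrichs mollifier, and $[P,WJ]\to[P,W]$ strongly on $L^2$.

*Smoothness.* Suppose $\varphi\in H^{N-1/2}$ with $N\ge1/2$. For $0<t\le1$ set
$$\rho=(G^2+\eta^2\langle\xi\rangle^2)^{1/2},\qquad b_t=\Big(\frac\rho{1+t\rho}\Big)^N,\qquad w_t=Gb_t^2.$$
Then
$$H_pw_t=b_t^2\Big(H_pG+\frac{2N}{1+t\rho}\,\frac{G^2H_pG+\eta^2G\langle\xi\rangle H_p\langle\xi\rangle}{\rho^2}\Big).$$
The bracket is bounded, and $\eta^2|G|\langle\xi\rangle/\rho^2\le\eta/2$. For a small fixed $\eta>0$, (H) therefore gives
$$H_pw_t+C(p-\lambda)^2b_t^2\ge\tfrac\delta2b_t^2\qquad(|\xi|\ge1/\delta).$$
The quantizations $B_t,W_t$ are bounded families in $\Psi^N,\Psi^{2N+1}$. For fixed $t>0$ they lie in $\Psi^0,\Psi^1$. The sharp Gårding inequality gives, uniformly in $t$,
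$$\tfrac\delta2\|B_tu\|^2\le\operatorname{Re}\langle i[P,W_t]u,u\rangle+C\|B_t(P-\lambda)u\|^2+C\|u\|_{N-1/2}^2.$$
By density this applies to $u=\varphi$, for which the first two terms on the right vanish. Letting $t\to0$ gives $\varphi\in H^N$. By induction, $\varphi$ is smooth.

*Finiteness.* The sharp Gårding inequality and (H) also give
$$i[P,A]+C(P-\lambda)^2\ge\delta-C\Lambda^{-1}\qquad(\lambda\in I).\tag{7}$$
Hence $\delta\|\varphi\|^2\le C\|\varphi\|_{-1/2}^2$ for every such eigenfunction. Compactness excludes an infinite orthonormal sequence of them.

*Proof of (6).* Fix $\lambda_0\in I$. Since $\Lambda^{-1/2}$ is compact, $\|\Lambda^{-1/2}1_{0<|P-\lambda_0|<r}\|\to0$ as $r\to0$. Thus, for each $\eta>0$,
$$\Lambda^{-1}\le\eta+C_\eta\big((P-\lambda_0)^2+\Pi\big).$$
With (7), this proves (6) at $\lambda_0$, and then near $\lambda_0$ with a smaller $a$. A finite cover of $I$ finishes the proof. ∎

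## 4. Proof of Theorem 1

### The weighted estimate

Choose an integer $J\ge m/4$. Define a trigonometric polynomial $f$ by $f(0)=0$ and $f'(t)=1-c_J(1-\cos t)^J$, where $c_J$ makes the mean of $f'$ vanish. For $J=1$ this is $f=\sin$.

We have $|f'(t)-1|\le C|t|^{m/2}$. Interpolation between integer powers gives $\||A|^{m/2}u\|\le C\|u\|_{m/2}$. Hence
$$\|(f'(A/R)-1)u\|\le CR^{-m/2}\|u\|_{m/2},\qquad\|Fu\|_r\le C_r\|u\|_{r+1}.\tag{8}$$
The second bound follows from $F=R\int(e^{i\tau A/R}-1)\,d\varpi(\tau)$.

Let $c_0=\min(1,a/4)$. For a constant $C_1\ge1$ chosen below, independently of $\kappa$, consider
$$h\le\varepsilon\le\kappa\gamma_s(\nu)/c_0,\qquad R=C_1(\varepsilon/\nu)^{1/m},\qquad T=e^{-\varepsilon F}P_\nu e^{\varepsilon F}.$$
Then $R\ge1/h$, $\nu/\varepsilon\le h^m$ and
$$\varepsilon R=C_1(\varepsilon/h)^{1+1/m}.\tag{9}$$
For $1<s<\infty$ and $s=\infty$ respectively, we have
$$R\varepsilon^{\frac s{s-1}}=C_1(\varepsilon/\gamma_s)^{\frac1m+\frac s{s-1}},\qquad\varepsilon R=C_1(\varepsilon/\gamma_\infty)^{1+\frac1m}\log\tfrac1\nu.$$
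So, with $\kappa$ as in the theorem and $\nu$ small, $\varepsilon$ is as small as we wish and Lemma 3 applies to both $P$ and $Q$.

**Proposition 5.** *Let $\operatorname{Re}\omega\in I$, $\operatorname{Im}\omega\ge-c_0\varepsilon$, $u\in H^m$ and $g=(T-\omega)u$. Then*
$$\|u\|\le C\varepsilon^{-1}\|g\|+C\|\Pi u\|,\tag{10}$$
*and for $\lambda'\in E\setminus\{\omega\}$,*
$$\|\Pi_{\lambda'}u\|\le C\frac{\|g\|+(\varepsilon^2+\nu)\|u\|}{|\omega-\lambda'|}+C\varepsilon\|u\|.\tag{11}$$
*Consequently, if $\operatorname{dist}(\omega,E)\ge C_4(\varepsilon^2+\nu)$ with $C_4$ large, then*
$$\|(T-\omega)^{-1}\|\le C\big(\varepsilon^{-1}+\operatorname{dist}(\omega,E)^{-1}\big).\tag{12}$$

*Proof.* Write $\omega=\lambda+i\tau$. By (4),
$$-\operatorname{Im}\langle g,u\rangle\ge\varepsilon\langle i[P,F]u,u\rangle+\nu(q-C\varepsilon)\|u\|_{m/2}^2+(\tau-C\varepsilon^2-C\nu)\|u\|^2.$$
By (5), (8) and Young's inequality,
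$$\langle i[P,F]u,u\rangle\ge\langle i[P,A]u,u\rangle-(a/4+C/R)\|u\|^2-C_3R^{-m}\|u\|_{m/2}^2.$$
Here $C_3$ is independent of $C_1$ and $\kappa$. Choose $C_1$ with $C_3C_1^{-m}\le q/2$, so that $\varepsilon C_3R^{-m}\le q\nu/2$.

Since $P$ is self-adjoint and bounded on $H^{m/2}$,
$$\operatorname{Re}\langle g,(P-\lambda)u\rangle\ge\|(P-\lambda)u\|^2-C\varepsilon\|u\|^2-C\nu\|u\|_{m/2}^2.$$
Add $C_M\varepsilon$ times this inequality to the first one, and use (6). We obtain
$$C\|g\|\|u\|+C_M\varepsilon\|\Pi u\|^2\ge\Big(\tfrac34a\varepsilon+\tau-C\big(\tfrac\varepsilon R+\varepsilon^2+\nu\big)\Big)\|u\|^2+\nu\big(\tfrac q2-C\varepsilon\big)\|u\|_{m/2}^2.$$
The right side is at least $a\varepsilon\|u\|^2/4$. This proves (10).

Next let $P\varphi=\lambda'\varphi$ with $\|\varphi\|=1$, and put $\psi=\varphi+\varepsilon F\varphi$. By Lemma 4 and (8), $F\varphi=O(1)$ in $H^m$. We have $P_\varepsilon^*=P-\varepsilon[P,F]+O(\varepsilon^2)$ and $[P,F]\varphi=(P-\lambda')F\varphi$. The first order terms cancel, so $(P_\varepsilon^*-\lambda')\psi=O(\varepsilon^2)$.

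Also $Q_\varepsilon:L^2\to H^{-m}$ is uniformly bounded. Therefore
$$\langle g,\psi\rangle=(\lambda'-\omega)\langle u,\psi\rangle+O(\varepsilon^2+\nu)\|u\|,$$
which gives (11).

Insert (11) into (10) and absorb the terms in $\|u\|$. Since $T-\omega:H^m\to L^2$ is Fredholm of index zero, (12) follows. ∎

### Part (b)

Take $\varepsilon=\max(h,-\operatorname{Im}\omega)/c_0$. If $\operatorname{dist}(\omega,E)\ge h$, then
$$\operatorname{dist}(\omega,E)\ge c_0\varepsilon\ge C_4(\varepsilon^2+\nu).$$
By (12), $\|(P_\nu-\omega)^{-1}\|\le C\varepsilon^{-1}e^{C\varepsilon R}$. Together with (9), this proves (b).

### Part (a)

By (b), it remains to study the disc $|\omega-\lambda|<h$ for each $\lambda\in E$. Let $\mathcal P$ be the Riesz projection of $P_\nu$ for this disc. On its boundary, $\|(P_\nu-\omega)^{-1}\|\le C/h$. Put $V=\operatorname{Ran}\Pi_\lambda$ and $Q_0=\Pi_\lambda Q|_V$.

*Step 1: $\operatorname{rank}\mathcal P\le\dim V$.* Take $\varepsilon=h/c_0$. The corresponding Riesz projection $\mathcal P'$ of $T$ has the same rank as $\mathcal P$. By (12), its contour can be shrunk to radius $C_4(\varepsilon^2+\nu)$, and
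$$\|(T-\lambda)\mathcal P'\|=O(h^2+\nu)=o(h).$$
For $u\in\operatorname{Ran}\mathcal P'$, apply (10) and (11) with $\omega=\lambda$. They give $\|u\|\le o(1)\|u\|+C\|\Pi_\lambda u\|$. So $\Pi_\lambda$ is injective on $\operatorname{Ran}\mathcal P'$.

*Step 2: the reduced resolvent.* We use Mourre's theorem [M, PSS] in the following form. Suppose $P'\in\Psi^0$ is self-adjoint, so that its iterated commutators with $A$ are bounded. Suppose also that $1_U(P')\,i[P',A]\,1_U(P')\ge c\,1_U(P')$ for some $c>0$ and an open interval $U\ni\lambda$. Then $\langle A\rangle^{-1}(P'-\lambda-iy)^{-1}\langle A\rangle^{-1}$ is bounded uniformly for real $y\ne0$.

The operator $P'=P+\Pi_\lambda$ satisfies (H), and $\lambda$ is not one of its eigenvalues. So Lemma 4, with $I=\{\lambda\}$, verifies the hypothesis. Put
$$S=(P'-\lambda-ih)^{-1}(1-\Pi_\lambda)=(P-\lambda-ih)^{-1}(1-\Pi_\lambda).$$
For fixed $g,g'\in C^\infty$ and $r\ge0$,
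$$\langle Sg,g'\rangle=O(1),\qquad\|Sg\|_r+\|S^*g\|_r=O(h^{-r-1/2}).\tag{13}$$
The first bound is Mourre's theorem. The case $r=0$ follows from $h\|Sg\|^2=|\operatorname{Im}\langle Sg,g\rangle|$. The function $Sg$ is smooth by ellipticity, and commuting $\Lambda^r$ with $P$ gives $h\|Sg\|_r\le C+C\|Sg\|_{r-1}$. Induction and interpolation give all $r\ge0$. The same argument applies to $S^*$.

*Step 3: the range of $\mathcal P$.* Put $Y=(1+i\nu SQ)|_V$ and $B=\lambda-i\nu Q_0$. From $(P-\lambda)S=1-\Pi_\lambda+ihS$ we get, on $V$,
$$(P_\nu-\lambda)Y=-i\nu Q_0-\nu hSQ+\nu^2QSQ.$$
Since $\nu=h^{m+1}$, (13) gives $P_\nu Y-YB=O(\nu h^{1/2})$. Integrate the identity
$$(\omega-P_\nu)^{-1}Y=Y(\omega-B)^{-1}+(\omega-P_\nu)^{-1}(P_\nu Y-YB)(\omega-B)^{-1}$$
over $|\omega-\lambda|=h$. This gives
$$\mathcal PY=Y+O(\nu h^{-1/2})=\mathrm{Id}_V+O(\nu h^{-1/2}).$$
By Step 1, $\mathcal PY$ is a bijection from $V$ onto $\operatorname{Ran}\mathcal P$. In particular,
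$$\|(1-\Pi_\lambda)u\|\le C\nu h^{-1/2}\|u\|\qquad(u\in\operatorname{Ran}\mathcal P).\tag{14}$$

*Step 4: the effective matrix.* Put $Z=\Pi_\lambda(1+i\nu QS)$. Then
$$Z(P_\nu-\lambda)=-i\nu Q_0\Pi_\lambda+\Xi,\qquad\Xi=-\nu h\Pi_\lambda QS+\nu^2\Pi_\lambda QSQ.$$
By (13) and $S\Pi_\lambda=0$, we have $\Xi=O(\nu h^{1/2})$ and $\Xi\Pi_\lambda=O(\nu^2)$.

By (14), on $\operatorname{Ran}\mathcal P$ we therefore have $\Xi=O(\nu^2)$ and $Z=\Pi_\lambda+O(\nu^2/h)$. Thus $Z:\operatorname{Ran}\mathcal P\to V$ has a uniformly bounded inverse, and
$$ZP_\nu Z^{-1}=\lambda-i\nu Q_0+O(\nu^2).$$
The matrix $\lambda-i\nu Q_0$ is normal and of fixed size. So the perturbation moves its eigenvalues, counted with multiplicity, by $O(\nu^2)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We first check that $\mathcal K_s\subset\Psi^0_s$ for $1<s<\infty$. The kernel of $K\in\mathcal K_s$ is Gevrey-$s$. Take a compactly supported Gevrey-$s$ function $\vartheta$ whose $2\pi\mathbb Z^n$-translates sum to $1$. Then $K=\operatorname{Op}_0(b)$ with
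$$b(x,\xi)=\int K(x,x-y)\vartheta(y)e^{-iy\cdot\xi}\,dy.$$
Integrating by parts $|\beta|$ times in $\partial_x^\alpha\partial_\xi^\beta b$ gives $b\in S^0_s$.

For $\lambda\in\operatorname{spec}_{\rm ess}P$ and $\eta>0$, let $\mathcal U_{\lambda,\eta}$ be the set of $K\in\mathcal K_s$ for which there are $\nu<\eta$ and $\omega\in\operatorname{spec}(P_\nu+K)$ with
$$|\operatorname{Re}\omega-\lambda|<3\eta,\qquad|\operatorname{Im}\omega+\gamma(\nu)|<\eta\gamma(\nu).$$
This set is open, because isolated eigenvalues persist under small bounded perturbations. It suffices to prove that it is dense. Theorem 2 then follows by intersecting over $\eta=1/j$ and a countable dense set of $\lambda$.

The operators with $K_0=1_{\Lambda\le J}K_01_{\Lambda\le J}$ for some $J$ are dense in $\mathcal K_s$. They satisfy $\|\operatorname{ad}_\Lambda^kK_0\|\le(2J)^k\|K_0\|$. Replacing $P$ by $P+K_0$, we need only find arbitrarily small elements of $\mathcal U_{\lambda,\eta}$. We shall use only that $P=P^*\in\Psi^0$ and, if $s<\infty$, the bound
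$$\|\operatorname{ad}_\Lambda^kP\|\le C^{k+1}k!,\tag{15}$$
which follows from Lemma 2.

### Step 1: localized approximate eigenfunctions

There are a sequence $R\to\infty$ and unit vectors $v=v_R$ with
$$v=1_{|\Lambda-R|\le\sqrt R}\,v,\qquad\|(P-\lambda)v\|\to0.\tag{16}$$

To see this, let $\ell$ be large. Weyl's criterion gives a unit vector $u$ with $1_{\Lambda\le\ell^2+\ell}\,u=0$ and $\|(P-\lambda)u\|\le1/\ell$. Take a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and put $\chi_r=\ell^{-1/2}\chi((\Lambda-r)/\ell)$. Then $\int\chi_r^2\,dr=1$.

Plancherel's theorem in $r$ and $\|[P,e^{it\Lambda}]\|\le C|t|$ give $\int\|[P,\chi_r]u\|^2dr\le C\ell^{-2}$. Hence
$$\int\|(P-\lambda)\chi_ru\|^2dr\le C\ell^{-2}\int\|\chi_ru\|^2dr.$$
For some $R\ge\ell^2$, the normalized vector $\chi_Ru$ therefore satisfies (16) with error $O(1/\ell)$.

### Step 2: parameters

All limits below are along this sequence. By continuity, we can choose $\nu\to0$ with $\gamma:=\gamma(\nu)=\nu(R^m-1)$.

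Put $w=R^{1/s}$ if $s<\infty$, and $w=\log R$ if $s=\infty$. Then $X:=\gamma R/w\to\infty$. Indeed, in the two cases,
$$X\ge(\gamma/\gamma_s)^{\frac{(m+1)s-1}{ms}},\qquad X\ge c(\gamma/\gamma_\infty)^{1+\frac1m}.$$
Fix a large constant $k$, and put
$$H=kw,\qquad L=X^{-1/3}R,\qquad d=X^{-1/6}\gamma=\gamma^{5/6}(w/R)^{1/6}.$$
Since $\gamma$ is bounded, we have
$$cR^{2/3}\le L=o(R),\quad R^{-1}\le d=o(\gamma),\quad d\log R\to0,\quad\frac{\gamma L}R+\frac HL=o(d),\quad\nu\ge R^{-m-1}.\tag{17}$$

We now use $f(t)=1-(\sin t/t)^2$, which is the Fourier transform of a compactly supported measure. It satisfies $0\le f(t)\le\min(1,t^2)$, and $f(t)\ge1/4$ for $|t|\ge1$.

Let $F=L'f((\Lambda-c)/L')$ with $c\in\mathbb R$ and $L'\ge L$. For $0<\theta\le8H/L'$, Lemma 3 with $A=\Lambda-c$ gives
$$e^{\theta F}Pe^{-\theta F}=P+O(\theta).\tag{18}$$
For $s<\infty$ this is the analytic case of that lemma, by (15). For $s=\infty$ its hypothesis holds because $\theta\le R^{-1/2}$ and $\theta L'\le8k\log R$.

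### Step 3: the resolvent is large

**Claim.** *For large $R$ there are $z=\lambda-i\gamma+\zeta$, with $|\operatorname{Re}\zeta|\le2\eta$ and $|\operatorname{Im}\zeta|\le d$, and $u\in H^m$ with $\|u\|=1$ and $\|(P_\nu-z)u\|\le e^{-H}$.*

Suppose not. Along a subsequence, $(P_\nu-z)^{-1}$ is then holomorphic on this rectangle, with norm at most $e^H$. By ellipticity of $Q$ and duality, its norm $H^{-m}\to L^2$ is at most $C\nu^{-1}e^H$.

Put $W=(\nu Q-\gamma)1_{|\Lambda-R|\le L}$. Then $\|W\|\le C\gamma L/R=o(d)$. On the union $\Gamma$ of the two horizontal sides of the rectangle, we compare
$$g=\langle(P_\nu-z)^{-1}v,v\rangle,\quad g_1=\langle(P-\lambda-\zeta-iW)^{-1}v,v\rangle,\quad g_0=\langle(P-\lambda-\zeta)^{-1}v,v\rangle.$$

Let $u_1=(P-\lambda-\zeta-iW)^{-1}v$. Use (18) with $F=Lf((\Lambda-R)/L)$ and $\theta=8H/L=o(d)$. Since $F$ commutes with $W$, we get $\|e^{\theta F}u_1\|\le2d^{-1}\|e^{\theta F}v\|$.

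On the spectral support of $v$ we have $\theta F\le8HR/L^2=8k\gamma X^{-1/3}\to0$. Where $|\Lambda-R|>L$ we have $\theta F\ge2H$. Hence
$$\|1_{|\Lambda-R|>L}u_1\|\le Cd^{-1}e^{-2H}.$$
In $H^{-m}$ we have $(P_\nu-z)u_1=v-i(\nu Q-\gamma)1_{|\Lambda-R|>L}u_1$. Thus, for $k>m+2$,
$$|g-g_1|\le C\nu^{-1}d^{-1}e^{-H}\to0\quad\text{uniformly on }\Gamma.$$

The resolvent identity gives $|g_1-g_0|\le2\|W\|\|(P-\lambda-\zeta)^{-1}v\|^2$. By the spectral theorem, the integral of this bound over a full horizontal line is $2\pi\|W\|/d=o(1)$. Therefore
$$\int_\Gamma|g-g_0|\,|d\zeta|\to0.\tag{19}$$

Now put $\Phi(\zeta)=\exp(-(\zeta/\eta)^{2N})$ with $N=\lceil\log R\rceil$. Since $Nd\to0$, we have $\operatorname{Re}(\zeta/\eta)^{2N}\ge\frac12|\zeta/\eta|^{2N}$ when $|\operatorname{Im}\zeta|\le d$ and $|\operatorname{Re}\zeta|\ge\eta/2$. So $|\Phi|\le e$ on the strip $|\operatorname{Im}\zeta|\le d$. On the vertical sides of the rectangle,
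$$|\Phi|\le e^{-4^N/2}=o(e^{-H}),$$
because $4^N\ge R$ and $H=o(R)$.

Orient $\Gamma$ counterclockwise. Cauchy's theorem gives $\int_\Gamma\Phi g\,d\zeta\to0$.

On the other hand, $|g_0|\le1/d\le R$ on the lines $\operatorname{Im}\zeta=\pm d$. Extending $\Gamma$ to these full lines changes $\int_\Gamma\Phi g_0\,d\zeta$ by $o(1)$. By the spectral theorem,
$$\int_\Gamma\Phi g_0\,d\zeta=-2\pi i\langle\Phi(P-\lambda)v,v\rangle+o(1)\to-2\pi i.$$
Here we used (16) and $|1-\Phi(x)|\le x^2/\eta^2$ for real $x$. This contradicts (19) and proves the claim.

### Step 4: frequency truncation

Take $z,u$ from the claim. Put
$$R'=4^{1+1/m}R,\qquad F=R'f(\Lambda/R'),\qquad\theta=\frac H{2R'},\qquad y=e^{\theta F}u.$$
Then $\|y\|\ge1$ and $\|e^{\theta F}\|\le e^{H/2}$. Take the imaginary part of $\langle e^{\theta F}(P_\nu-z)u,y\rangle$. By (17) and (18),
$$\nu\langle Qy,y\rangle\le(\gamma+d+C\theta+e^{-H/2})\|y\|^2\le2\gamma\|y\|^2.$$
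Thus $\langle\Lambda^my,y\rangle\le2R^m\|y\|^2$. Chebyshev's inequality gives
$$\|y\|\le\sqrt2\,\|1_{\Lambda\le R'/4}\,y\|\le\sqrt2\,e^{H/32}.$$

Let $\chi=1_{\Lambda\le R'}$. Where $\Lambda>R'$ we have $\theta F\ge H/8$. So (18) yields
$$\|(1-\chi)u\|+\|(1-\chi)Pu\|\le Ce^{-H/8}\|y\|\le Ce^{-H/12}.$$
Moreover,
$$(P_\nu-z)\chi u=\chi(P_\nu-z)u+(1-\chi)Pu-P(1-\chi)u.$$
Define $\tilde u=\chi u/\|\chi u\|$, $\omega=\langle P_\nu\tilde u,\tilde u\rangle$ and $r=(P_\nu-\omega)\tilde u$. Then
$$r\perp\tilde u,\qquad\|r\|+|\omega-z|\le Ce^{-H/12}.$$

### Step 5: the perturbation

Put
$$K=-\langle\cdot,\tilde u\rangle r-\langle\cdot,r\rangle\tilde u.$$
This operator is self-adjoint, and $(P_\nu+K)\tilde u=\omega\tilde u$. For $k>12$ we have $|\omega-z|=o(\gamma)$. Hence, for large $R$, $\omega$ satisfies the inequalities defining $\mathcal U_{\lambda,\eta}$. It remains to show that $K$ is small in $\mathcal K_s$. Note that $\|\nu Q\chi\|\le C$.

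*The case $s=\infty$.* We have $\|\tilde u\|_j+\|r\|_j\le C_jR^j$ for every $j\ge0$. By interpolation,
$$\|\Lambda^jK\Lambda^j\|_{HS}\le2\|\tilde u\|_j\|r\|^{1/2}\|r\|_{2j}^{1/2}\le CR^{2j-k/24}.$$
For any prescribed $j$, this tends to zero once $k>48j$. So $K$ can be placed in any neighbourhood of $0$.

*The case $s<\infty$.* We have $\Lambda^jP=\sum_i\binom ji(\operatorname{ad}_\Lambda^iP)\Lambda^{j-i}$. With (15), this gives $\|e^{\theta_0\Lambda}r\|\le Ce^{\theta_0R'}$ for some fixed $\theta_0>0$. Splitting $r$ at frequency $2R'$, we obtain
$$\|e^{\Lambda^{1/s}}Ke^{\Lambda^{1/s}}\|_{HS}\le Ce^{(R')^{1/s}}\Big(e^{(2R')^{1/s}-kR^{1/s}/12}+e^{-\theta_0R'/2}\Big).$$
The ratio $R'/R$ does not depend on $k$, so this tends to zero for $k$ large.

Thus $\mathcal U_{\lambda,\eta}$ is dense, and Theorem 2 is proved. ∎
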